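\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\Bc{\mathcal B}
\newcommand\Ec{\mathcal E}
\newcommand\Hc{\mathcal H}
\newcommand\Ic{\mathcal I}
\newcommand\Kc{\mathcal K}
\newcommand\Lc{\mathcal L}
\newcommand\Pc{\mathcal P}
\newcommand\Rc{\mathcal R}
\newcommand\Sc{\mathcal S}
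\newcommand\Xc{\mathcal X}
\newcommand\kk{\mathsf k}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title{\bf\Large Global regularity and finite-time blow-up for\\ Dirac--Klein-Gordon systems in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study large solutions of Dirac--Klein-Gordon systems in $1+2$ dimensions, with arbitrary masses and arbitrary charge-conserving couplings. We prove global regularity for data of any size as soon as one of the two couplings is the Lorentz scalar one. This condition is sharp. For every other pair of couplings we construct a multi-component version of the system, Lagrangian whenever the original one is, for which smooth compactly supported data of arbitrarily small charge blow up in finite time. This happens although the conserved charge is subcritical for the usual scaling. The singularity is asymptotically self-similar under a dilation composed with a Lorentz boost.
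\end{abstract}

%=====================================================================
\section{Introduction}

Let $\psi:\RR^{1+2}\to\CC^2$ be a spinor of mass $M\in\RR$ and $v:\RR^{1+2}\to\RR$ a scalar field of mass $m\ge0$. The Dirac--Klein-Gordon system (DKG) with general couplings \cite{Bachelot,DW} reads
\begin{equation}\label{eq:DKG1}
-i\gamma^\mu\del_\mu\psi+M\psi=vF\psi,\qquad -\Box v+m^2v=\psi^*H\psi .
\end{equation}
Here $\Box=-\del_t^2+\Delta$ and $F,H$ are constant $2\times2$ matrices. The Dirac matrices anticommute, $\gamma^0$ is Hermitian with square $I_2$, and $\gamma^1,\gamma^2$ are skew-Hermitian with square $-I_2$. We use the labels of Dong and Wyatt \cite{DW} for the following conditions, allowing a real factor in the two on the right:
$$
\begin{array}{llcll}
\textbf{H1a}& F^*\gamma^0=\gamma^0F, &\qquad& \textbf{H1b}& F\in\RR I_2,\\[3pt]
\textbf{H2a}& H^*=H, && \textbf{H2b}& H\in\RR\gamma^0 .
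\end{array}
$$
Conditions \textbf{H1a} and \textbf{H2a} are \textbf{assumed throughout}. They make the charge $\|\psi(t)\|_{L^2}^2$ constant and keep $v$ real. Conditions \textbf{H1b} and \textbf{H2b} say that the corresponding coupling is the Lorentz scalar one, which has a null structure.

As in Yukawa theories with an internal symmetry, we allow several flavours. Given Hermitian $N\times N$ matrices $T_1,\dots,T_K$, we consider $\psi:\RR^{1+2}\to\CC^2\otimes\CC^N$ and $v:\RR^{1+2}\to\RR^K$ solving
\begin{equation}\label{eq:DKG}
\begin{aligned}
-i\gamma^\mu\del_\mu\psi+M\psi&=\sum_{k=1}^K v_k\,(F\otimes T_k)\psi,\\
-\Box v_k+m^2v_k&=\psi^*(H\otimes T_k)\psi,\qquad 1\le k\le K,
\end{aligned}
\end{equation}
with initial data
\begin{equation}\label{eq:ID}
(\psi,v,\del_tv)(0)=(\psi_0,v^0,v^1).
\end{equation}
System \eqref{eq:DKG1} is the case $N=K=1$, $T_1=1$. The charge is conserved for every choice of the $T_k$.

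\subsection{Main results}

We determine the couplings for which conservation of charge leads to global regularity.

\begin{theorem}\label{thm:global}
Let $M\in\RR$, $m\ge0$, and assume \textbf{H1b} or \textbf{H2b}. Let $N,K$ and the Hermitian matrices $T_k$ be arbitrary, and let $n\ge2$ be an integer. Then for all data
$$(\psi_0,v^0,v^1)\in H^n\times H^{n+1}\times H^n,$$
of any size, the problem \eqref{eq:DKG}--\eqref{eq:ID} has a unique global solution, with $(\psi,v,\del_tv)$ continuous in time with values in this space.
\end{theorem}

\begin{theorem}\label{thm:blowup}
Assume that \textbf{H1b} and \textbf{H2b} both fail. Then there exist $N,K$ and Hermitian matrices $T_1,\dots,T_K$ with the following property. For all $M\in\RR$, $m\ge0$ and $\eps>0$ there are $C^\infty$ data, supported in the unit disc and satisfying
$$\|\psi_0\|_{L^2}+\|v^0\|_{L^2}\le\eps,$$
for which the solution of \eqref{eq:DKG}--\eqref{eq:ID} blows up in finite time.
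\end{theorem}

\begin{corollary}
Fix $M,m,F,H$. All the systems \eqref{eq:DKG} have global smooth solutions for all data in $C_c^\infty$ if and only if \textbf{H1b} or \textbf{H2b} holds.
\end{corollary}

\begin{remark}
Dong and Wyatt \cite{DW} proved global existence for \eqref{eq:DKG1} under \textbf{H1b} or \textbf{H2b}, for $M=0$, $m=1$ and small compactly supported data. Gr\"unrock and Pecher \cite{GP} treated large data when both conditions hold. Theorem \ref{thm:global} removes the restrictions on the size, the support and the masses from the first result, and one of the two structural conditions from the second. Theorem \ref{thm:blowup} shows that the remaining condition cannot be removed for the family \eqref{eq:DKG}.
\end{remark}

\begin{remark}
If $H=\gamma^0F$, for example if $F=\gamma^0$ and $H=I_2$, then \eqref{eq:DKG} is the Euler--Lagrange system of
$$
\psi^*\gamma^0(i\gamma^\mu\del_\mu-M)\psi+\sum_k\Big(\tfrac12\big(|\del_tv_k|^2-|\nabla v_k|^2-m^2v_k^2\big)+v_k\,\psi^*(H\otimes T_k)\psi\Big).
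$$
Blow-up therefore occurs in Lagrangian field theories with the standard kinetic terms and with conserved energy and momentum. Among these couplings, only the Lorentz invariant one gives global regularity for all $T_k$.
\end{remark}

\begin{remark}\label{rem:massless}
If $M=m=0$, the system is invariant under
\begin{equation}\label{eq:iso}
(\psi,v)\mapsto(\lambda^{3/2}\psi,\lambda v)(\lambda t,\lambda x).
\end{equation}
As $\lambda\to0$ the norm $\|v^0\|_{L^2}$ is unchanged, while the other parts of the norm in $H^n\times H^{n+1}\times H^n$ tend to zero. So in the massless case Theorem \ref{thm:blowup} gives blow-up from $C_c^\infty$ data that are arbitrarily small in any of these spaces. The supports of these data are not uniformly bounded.
\end{remark}

\begin{remark}
The numbers $N,K$ in Theorem \ref{thm:blowup} are large and we do not estimate them. We do not decide whether blow-up occurs for $N=K=1$. The theorem does show that a proof of global regularity for \eqref{eq:DKG1} under \textbf{H1a} and \textbf{H2a} alone would have to use the number of components. Theorem \ref{thm:global} makes no claim about decay, and it does not reach the low regularity of \cite{GP}.
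\end{remark}

\subsection{Previous work on the DKG system}

\noindent\textbf{Small data.} The study of general couplings goes back to Bachelot \cite{Bachelot} in three space dimensions. In two dimensions, with $M=0$ and $m=1$, sharp decay and scattering were proved in \cite{DW}, and the support assumption was removed in \cite{DLMY,Zhang}. For positive masses see \cite{BB} and the references there. \vspace{5pt}

\noindent\textbf{Large data.} Global existence in one dimension is due to Chadam \cite{Chadam}. In two dimensions, under \textbf{H1b} and \textbf{H2b}, local theory at low regularity was developed in \cite{Bournaveas,DFS2}. Gr\"unrock and Pecher \cite{GP} then proved global well-posedness in $L^2\times H^{1/2}\times H^{-1/2}$, using both null structures through bilinear estimates in Bourgain spaces. D'Ancona and Selberg \cite{DS} proved global well-posedness for the two-dimensional Maxwell--Dirac system, whose Lorentz invariant vector coupling is not of the form \eqref{eq:DKG}. We know of no earlier global result for arbitrary data with a single null structure, and of no earlier blow-up result for smooth solutions of a charge-conserving DKG system in two dimensions. \vspace{5pt}

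\noindent\textbf{Blow-up for systems.} The closest precedents for Theorem \ref{thm:blowup} are the examples of Tao \cite{Tao1,Tao2} for supercritical defocusing wave and Schr\"odinger systems. We follow his order of construction: first the densities of the conserved quantities, then the field by a Nash embedding, and last the nonlinearity.

\subsection{Major difficulties and challenges}

The energy of a DKG system has no sign, so the charge is the only coercive conserved quantity. It is subcritical for \eqref{eq:iso}: a solution concentrating at scale $\lambda$ in this way would need a charge of order $\lambda^{-1}$. This rules out the usual self-similar blow-up, and suggests global regularity for all couplings.

The suggestion is misleading, because a coupling that is not Lorentz invariant becomes stronger in a boosted frame. In the coordinates $\tau=(t+x^1)/2$, $u=(t-x^1)/2$, $y=x^2$, the map
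\begin{equation}\label{eq:S}
S_\lambda(\tau,u,y)=(\lambda\tau,\lambda^5u,\lambda^3y)
\end{equation}
is a dilation composed with a boost. If \textbf{H1b} and \textbf{H2b} both fail, concentration according to $S_\lambda$ needs only a charge of order $\lambda$. Concentration along a light ray is familiar from Lindblad's counterexamples to local existence at low regularity \cite{Lindblad}. Here it has to arise from smooth data.

A second difficulty is the rigidity of \eqref{eq:DKG}. In \cite{Tao1,Tao2} the nonlinearity is given by a smooth potential, which is fitted to the solution afterwards. We can choose only finitely many constants, and the same constants appear in both equations. Every scalar field introduced to drive the spinor must itself be produced by the spinor.

\subsection{Key ingredients and new ideas}

The proof of Theorem \ref{thm:global} is in physical space. The Dirac energy on hyperboloids of \cite{DLW} controls $\psi^*\gamma^0\psi$, as observed in \cite{DW}. We use this on the hyperboloids centred at an \emph{arbitrary} point, which are the level sets of the singular factor $1/s$ in the fundamental solution. The result is a pointwise estimate with a single logarithmic loss. Under \textbf{H2b} we apply it to the past of the point. Under \textbf{H1b} we apply it to the future, by a duality argument in the spirit of \cite{DFS1}. Combining a fundamental solution with a conserved flux, and closing with a logarithmic Gronwall inequality, are classical ideas \cite{EM,GS,BG}.

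For Theorem \ref{thm:blowup} we first construct an exact self-similar solution of the system obtained in the limit $\lambda\to0$. In this limit the charge current is an induced metric, and we realise a prescribed current with Nash's oscillations \cite{Nash}. The main new point is to do this exactly, inside a finitely generated algebra of functions closed under differentiation. Differentiation raises the degree by a bounded amount, whereas the quadratic source doubles it. This is why the system closes with finitely many fields. A stable manifold argument then restores the masses and the other lower order terms. Spectral methods of this kind are standard for self-similar blow-up; see \cite{GHW} for a discretely self-similar example.
\vspace{5pt}

\noindent\textbf{Outline.} Section \ref{sec:pre} collects preliminaries, and Section \ref{sec:global} proves Theorem \ref{thm:global}. The self-similar solution is constructed in Section \ref{sec:ss}. Theorem \ref{thm:blowup} is proved in Section \ref{sec:blowup}.

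%=====================================================================
\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}

Put $\alpha^a=\gamma^0\gamma^a$ for $a=1,2$, and $\beta=\gamma^0$. These matrices are Hermitian, anticommute and have square $I_2$. Together with $I_2$ they form a real basis of the Hermitian $2\times2$ matrices. With
$$A=\gamma^0F,\qquad D=\del_t+\alpha^a\del_a,\qquad P=-\Box,$$
system \eqref{eq:DKG} becomes
\begin{equation}\label{eq:sys}
D\psi+iM\beta\psi=i\sum_kv_k(A\otimes T_k)\psi,\qquad Pv_k+m^2v_k=\psi^*(H\otimes T_k)\psi .
\end{equation}
The matrix $A$ is Hermitian by \textbf{H1a}, and \textbf{H1b} means $A\in\RR\beta$.

We use the standard local theory. For $n\ge2$ the problem is locally well-posed in $H^n\times H^{n+1}\times H^n$, with finite speed of propagation. The solution continues, and keeps any higher regularity of its data, as long as its norm in $H^2\times H^3\times H^2$ stays bounded.

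The forward fundamental solution of $P+m^2$ is
\begin{equation}\label{eq:fund}
\frac{\cos(ms)}{2\pi s}\,\mathbf 1_{\{t>|x|\}},\qquad s=\sqrt{t^2-|x|^2}.
\end{equation}

\subsection{Charge flux through spacelike surfaces}

For a function $h$ on $\RR^2$ with $|\nabla h|\le1$, define
$$\Ec(h,\chi)=\int_{\RR^2}\big(\chi^*(I_2-\alpha^a\del_ah)\chi\big)(h(x),x)\,dx .$$
The integrand is nonnegative.

\begin{lemma}\label{lem:flux}
Let $\chi$ be smooth, compactly supported in space, and solve $D\chi=i\mathcal V\chi+f$ with $\mathcal V$ Hermitian. If $0\le h\le t$ and $|\nabla h|\le1$, then
$$\Ec(h,\chi)\le\|\chi(0)\|_{L^2}^2+2\int_0^t\!\!\int_{\RR^2}|\chi^*f|\,dx\,dt'.$$
\end{lemma}

\begin{proof}
Integrate $\del_t|\chi|^2+\del_a(\chi^*\alpha^a\chi)=2\Re\chi^*f$ over $\{0\le t'\le h(x)\}$.
\end{proof}

\subsection{Sums of squares}

We need the following case of Schm\"udgen's theorem \cite{Schmudgen}.

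\begin{theorem}\label{thm:sos}
Let $Z\subset\RR^d$ be a compact set which is the common zero set of finitely many real polynomials. Every polynomial that is strictly positive on $Z$ agrees on $Z$ with a finite sum of squares of polynomials.
\end{theorem}

%=====================================================================
\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

\subsection{The controlling quantity}

Fix $t_*<\infty$. By the local theory and approximation, it suffices to consider a solution on $[0,t_*)$ with data in $C_c^\infty$ and to bound its norm in $H^2\times H^3\times H^2$. In this section implicit constants depend only on $t_*$, the parameters of the system and the norm of the data in that space.

Define the nondecreasing function $Y\ge1$ by
$$
Y(t)^2=1+\|\psi_0\|_{H^1}^2+2\sum_{a,k}\int_0^t\!\!\int_{\RR^2}|\del_av_k|\,\big|(\del_a\psi)^*(A\otimes T_k)\psi\big|\,dx\,dt'.
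$$
Apply Lemma \ref{lem:flux} to $\psi$ and to $\del_a\psi$. For $0\le h\le t$ with $|\nabla h|\le1$ we get
\begin{equation}\label{eq:fluxes}
\Ec(h,\psi)\lesssim1,\qquad \Ec(h,\del_a\psi)\le Y(t)^2,\qquad\sup_{[0,t]}\|\psi\|_{H^1}\le Y(t).
\end{equation}

\begin{lemma}\label{lem:H2}
We have $\sup_{[0,t]}\|\psi\|_{H^2}\lesssim Y(t)^9$.
\end{lemma}

\begin{proof}
Call the left side $Z$, and write $Y=Y(t)$. On $[0,t]$, interpolation gives
$$\|\psi\|_{L^\infty}\lesssim\|\psi\|_{H^{5/4}}\lesssim Y^{3/4}Z^{1/4},\qquad\|\psi\|_{H^{3/2}}\lesssim Y^{1/2}Z^{1/2}.$$
The energy estimate for $v$ and the product rule in $H^{3/2}\cap L^\infty$ yield $\|v\|_{H^{5/2}}\lesssim1+Y^{5/4}Z^{3/4}$. Now differentiate the Dirac equation twice in space. The terms in which $v$ is not differentiated do not contribute to the $L^2$ estimate. The others are bounded in $L^2$ by
$$\|\nabla v\|_{L^\infty}\|\nabla\psi\|_{L^2}+\|\nabla^2v\|_{L^4}\|\psi\|_{L^4}\lesssim Y\|v\|_{H^{5/2}}.$$
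Hence $Z\lesssim Y+Y^{9/4}Z^{3/4}$, which gives the claim.
\end{proof}

\subsection{The scalar bilinear form against the fundamental solution}

\begin{proposition}\label{prop:key}
Let $(t_0,x_0)\in[0,t]\times\RR^2$. Let $\Omega$ be the set of $(t',x)\in[0,t]\times\RR^2$ with $|t'-t_0|>|x-x_0|$, and put $s=\sqrt{(t'-t_0)^2-|x-x_0|^2}$. Then
$$\int_\Omega\frac{|(\del_a\psi)^*(\beta\otimes T_k)\psi|}{s}\,dx\,dt'\lesssim Y(t)\log(2+Y(t)).$$
\end{proposition}

\begin{proof}
Let $|\xi|<1$ and $G=I_2-\xi_a\alpha^a>0$. Since $\beta$ anticommutes with $\xi_a\alpha^a$, we have $\beta G^{1/2}=(I_2+\xi_a\alpha^a)^{1/2}\beta$. Therefore $G^{1/2}\beta G^{1/2}=\sqrt{1-|\xi|^2}\,\beta$, and
\begin{equation}\label{eq:hidden}
\sqrt{1-|\xi|^2}\;|\chi^*(\beta\otimes T_k)\psi|\le\|T_k\|\,(\chi^*G\chi)^{1/2}(\psi^*G\psi)^{1/2}.
\end{equation}
A level set of $s$ consists of the two graphs $t'=h_\pm(x)=t_0\pm\sqrt{s^2+|x-x_0|^2}$. On them
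$$\sqrt{1-|\nabla h_\pm|^2}=\frac s{|t'-t_0|},\qquad dx\,dt'=\frac s{|t'-t_0|}\,dx\,ds .$$
Apply \eqref{eq:hidden} with $\xi=\nabla h_\pm$, the Cauchy--Schwarz inequality, and \eqref{eq:fluxes} for the truncations $\min(t,\max(0,h_\pm))$. The region $s\ge s_0$ then contributes at most
$$C\,Y(t)\int_{s_0\le s\le t_*}\frac{ds}s .$$
At fixed $t'$ we have $dx=2\pi s\,ds$ for radial integrands, so $\|s^{-1}\mathbf 1_{\{s<s_0\}}\|_{L^{4/3}_x}\lesssim s_0^{1/2}$. Also $\|\,|\nabla\psi||\psi|\,\|_{L^4}\lesssim\|\psi\|_{H^2}^2$. By Lemma \ref{lem:H2}, the region $s<s_0$ contributes at most $Cs_0^{1/2}Y(t)^{18}$. Choose $s_0=Y(t)^{-36}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The free Klein-Gordon solution with the data of $v$ has bounded gradient on $[0,t_*)$. So \eqref{eq:fund} gives
\begin{equation}\label{eq:dv}
|\del_av_k(t_1,x_1)|\lesssim1+\int_0^{t_1}\!\!\int_{|x_1-x_0|<t_1-t_0}\frac{|\del_a(\psi^*(H\otimes T_k)\psi)|(t_0,x_0)}{\sqrt{(t_1-t_0)^2-|x_1-x_0|^2}}\,dx_0\,dt_0 .
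\end{equation}

\noindent\textbf{Case H2b.} Proposition \ref{prop:key}, centred at $(t_1,x_1)$, gives $\|\nabla v(t_1)\|_{L^\infty}\lesssim Y(t_1)\log(2+Y(t_1))$. Insert this in the definition of $Y$ and use $\|\,|\nabla\psi||\psi|\,\|_{L^1}\lesssim Y$. We obtain
\begin{equation}\label{eq:Y}
Y(t)^2\lesssim1+Y(t)\log(2+Y(t))\int_0^tY(t')\,dt'.
\end{equation}

\noindent\textbf{Case H1b.} Now $A\in\RR\beta$. Insert \eqref{eq:dv} in the definition of $Y$. The constant term contributes $C\int_0^tY$. In the other term, integrate first in $(t_1,x_1)$, using Proposition \ref{prop:key} centred at $(t_0,x_0)$. What remains is
$$\int_0^t\|\del_a(\psi^*(H\otimes T_k)\psi)(t_0)\|_{L^1}\,dt_0\lesssim\int_0^tY(t_0)\,dt_0 .$$
So \eqref{eq:Y} holds again.

Let $W(t)=2+\int_0^tY$. In both cases $Y\lesssim W\log(2+Y)$. This implies $Y\lesssim W^2$, and then $W'=Y\lesssim W\log W$. Thus $W$ and $Y$ are bounded on $[0,t_*)$. Lemma \ref{lem:H2} bounds $\psi$ in $H^2$, and the energy estimate bounds $(v,\del_tv)$ in $H^3\times H^2$.
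\end{proof}

%=====================================================================
\section{A self-similar solution of the limiting system}\label{sec:ss}

\subsection{Rescaling}

From now on $A,H\notin\RR\beta$. Write $A=a_0I_2+a_1\alpha^1+a_2\alpha^2+a_3\beta$. Since $(a_0,a_1,a_2)\ne0$, the quantity $a_0+a_1\omega_1+a_2\omega_2$ vanishes for at most two unit vectors $\omega$. The same holds for $H$. After a rotation of the plane and a unitary change of basis in $\CC^2$, we may therefore assume
$$\alpha^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\alpha^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad A_{11}\neq0,\qquad H_{11}\ne0 .$$
Then $\beta$ is off-diagonal. Write $\psi=(\psi_+,\psi_-)$ with $\psi_\pm\in\CC^N$. In the coordinates $z=(\tau,u,y)$ of \eqref{eq:S},
$$D=\begin{pmatrix}\del_\tau&\del_y\\ \del_y&\del_u\end{pmatrix},\qquad P=\del_\tau\del_u-\del_y^2,\qquad t^2-|x|^2=4\tau u-y^2 .$$
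In particular $S_\lambda$ preserves light cones. From here on $\mu$ ranges over $\{\tau,u,y\}$, with weights $(w_\tau,w_u,w_y)=(1,5,3)$.

For $\lambda\ge0$ put $\Lambda=\operatorname{diag}(1,\lambda^2)$. Let $(E_\lambda)$ be the system \eqref{eq:sys} with $(A,H,M,m)$ replaced by
$$(\Lambda A\Lambda,\ \Lambda H\Lambda,\ \lambda^3M,\ \lambda^3m).$$
Thus $(E_1)$ is the original system. Direct substitution shows that
$$\Sc_\lambda(\psi_+,\psi_-,v)=(\lambda^{7/2}\psi_+,\lambda^{3/2}\psi_-,\lambda v)\circ S_\lambda$$
maps solutions of $(E_{\lambda'})$ to solutions of $(E_{\lambda\lambda'})$. In the limiting system $(E_0)$ the second Dirac equation is $\del_y\psi_++\del_u\psi_-=0$. We solve it by setting $(\psi_+,\psi_-)=(\phi_u,-\phi_y)$, where subscripts on $\phi$ denote derivatives.

\begin{proposition}\label{prop:ss}
Let $c_0\in\RR\setminus\{0\}$. There exist $N,K$, Hermitian $N\times N$ matrices $T_k$, and smooth maps $\phi:\RR^3\setminus\{0\}\to\CC^N$ and $v:\RR^3\setminus\{0\}\to\RR^K$ such that
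\begin{equation}\label{eq:model}
P\phi=i\sum_kv_kT_k\phi_u,\qquad Pv_k=c_0\,\phi_u^*T_k\phi_u .
\end{equation}
Moreover $\phi\circ S_2=2^{3/2}\phi$, $v\circ S_2=2^{-1}v$, and $\phi_u$ is nowhere zero.
\end{proposition}

The rest of this section proves Proposition \ref{prop:ss}.

\subsection{An algebra of scale invariant functions}

On $\RR^3\setminus\{0\}$ define
$$\rho=(\tau^{30}+u^6+y^{10})^{1/30},\qquad X_\mu=\rho^{-w_\mu}z^\mu,\qquad\vartheta_0=\kappa\log\rho,\qquad\vartheta_\mu=2\arctan X_\mu,$$
where $\kappa=2\pi/\log2$. Let $\Rc$ be the real algebra generated by
$$X_\mu,\qquad(1+X_\mu^2)^{-1},\qquad\cos\vartheta_0,\qquad\sin\vartheta_0 .$$
Its elements are invariant under $S_2$. We write $\vartheta$ for the vector of the four angles, and note that $e^{ik\cdot\vartheta}\in\Rc+i\Rc$ for $k\in\ZZ^4$. Put $\Hc_d=\rho^d\Rc$. We use four facts.

\begin{itemize}
\item[(R1)] The derivations $\delta_\mu=\rho^{w_\mu}\del_\mu$ preserve $\Rc$, because $\delta_\mu\log\rho=w_\mu^{-1}X_\mu^{30/w_\mu-1}$. Hence $\del_\mu\Hc_d\subset\Hc_{d-w_\mu}$.

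\item[(R2)] The coframe dual to the $\delta_\mu$ is $\theta^\mu=\rho^{-w_\mu}dz^\mu=dX_\mu+w_\mu X_\mu\,d\log\rho$. So the $\theta^\mu$ and the four forms $d\vartheta$ span the same $\Rc$-module.

\item[(R3)] The generators identify the quotient of $\RR^3\setminus\{0\}$ by $S_2$ with a compact real algebraic set. Its equations are $\sum X_\mu^{30/w_\mu}=1$, the equation of the circle, and those defining the three inverses. So $\Rc$ is dense in the continuous $S_2$-invariant functions. By Theorem \ref{thm:sos}, its strictly positive elements are sums of squares in $\Rc$.

\item[(R4)] If $d\ne-9$, every element of $\Hc_d$ has the form $\sum\del_\mu b_\mu$ with $b_\mu\in\Hc_{d+w_\mu}$. Indeed, let $\Gamma=\sum w_\mu z^\mu\del_\mu$. Then $\sum\del_\mu(w_\mu z^\mu\rho^df)=\rho^d(d+9+\Gamma)f$. The operator $d+9+\Gamma$ is invertible on $\Rc$, since $\Gamma X_\mu=0$ and $\Gamma e^{il\vartheta_0}=il\kappa e^{il\vartheta_0}$.
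\end{itemize}

Apply (R3) to a large constant minus the sum of the squares of $1$ and of the generators. This gives a vector $\nu$ with entries in $\Rc$ and $|\nu|=1$, whose entries include positive multiples of $1$ and of all the generators. Let $\Pc_n$ be the real span of the entries of $\nu^{\otimes n}$. These finite-dimensional spaces increase to $\Rc$, and products of elements of $\Pc_n$ and $\Pc_{n'}$ span $\Pc_{n+n'}$. Also $\delta_\mu\Pc_n\subset\Pc_{n+c}$. Here and below, \textbf{$c$ denotes an integer independent of $n$}, which may change from line to line.

\subsection{A timelike conserved current}

\begin{lemma}\label{lem:current}
There is a divergence-free vector field $j$ on $\RR^3\setminus\{0\}$ with $j^\mu\in\Hc_{w_\mu-8}$ that is everywhere future timelike, that is, $j^\tau>0$ and $4j^\tau j^u>(j^y)^2$.
\end{lemma}

\begin{proof}
Identify $j$ with the two-form $\omega=\iota_j(d\tau\wedge du\wedge dy)$. We first find a smooth, closed, future timelike $\omega$ with $S_\lambda^*\omega=\lambda\omega$ for all $\lambda>0$.

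Fix $z_0\ne0$. There is a curve $u=u_0(\tau)$, $y=y_0(\tau)$, $\tau\in\RR$, which passes through $z_0$, avoids the origin, satisfies $4u_0'>(y_0')^2$, and equals $(\tau^5,0)$ for large $|\tau|$. To see this, choose a compactly supported $y_0$ first and then $u_0$. Let $\ell(\tau)$ be smooth, positive and equal to $|\tau|$ for $|\tau|\ge1$. Set
$$p=\frac{u-u_0(\tau)}{\ell(\tau)^5},\qquad q=\frac{y-y_0(\tau)}{\ell(\tau)^3},\qquad\omega_0=\chi(p,q)\,dp\wedge dq,$$
where $\chi\ge0$ is smooth, has small support, and $\chi(0)>0$.

The form $\omega_0$ is closed and vanishes near the origin. Its vector field has $j^\tau=\chi\ell^{-8}$ and is tangent to the curves on which $p,q$ are constant. These curves are timelike for small $p,q$. So $\omega_0$ is future timelike wherever it is nonzero, and it is nonzero at $z_0$. Outside a compact set, $\omega_0$ agrees with a smooth form on $\RR^3\setminus\{0\}$ that is invariant under every $S_\lambda$. Consequently
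$$\int_0^\infty S_\lambda^*\omega_0\,\frac{d\lambda}{\lambda^2}$$
converges, locally with all derivatives, on $\RR^3\setminus\{0\}$. It is closed and has the required homogeneity. It is future timelike near $z_0$, and future timelike or zero everywhere. Since $\{\rho=1\}$ is compact, a finite sum of such forms is the desired $\omega$.

Cartan's formula gives $\omega=d(\iota_\Gamma\omega)$. Here $\iota_\Gamma\omega=\rho\sum f_\mu\theta^\mu$, with $f_\mu$ smooth functions of $X=(X_\tau,X_u,X_y)$. Replace the $f_\mu$ by polynomials in $X$ that are close to them in $C^1$. The exterior derivative of the new one-form is still future timelike, and its components lie in the stated spaces.
\end{proof}

\subsection{An exact algebraic embedding}

Let $d'$ be the differential along the planes $\tau=\text{const}$. For a real or complex vector $f$ with entries in $\Rc+i\Rc$, put $\phi=\rho^{3/2}f$ and define quadratic forms on these planes by
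$$g[f]=\rho^{-3}|d'\phi|^2,\qquad g=\rho^{-3}\big(j^\tau du^2-j^y\,du\,dy+j^udy^2\big).$$
Both have coefficients in $\Rc$ with respect to $\theta^u,\theta^y$, and $g$ is positive definite. Concatenating vectors adds their forms, and $g[f]=g[\Re f]+g[\Im f]$. We have the identity
$$2\Re(\phi_u^*P\phi)=\del_\tau|\phi_u|^2+\del_u|\phi_y|^2-2\del_y\Re(\phi_u^*\phi_y).$$
Since $j$ is divergence free, it follows that
\begin{equation}\label{eq:cons}
g[f]=Cg\ \text{ with a constant } C>0\quad\Longrightarrow\quad\Re(\phi_u^*P\phi)=0\ \text{ and }\ \phi_u\ne0 .
\end{equation}

\begin{lemma}\label{lem:nash}
Let $n$ be sufficiently large. For every vector $f$ with entries in $\Pc_n+i\Pc_n$ there are $C>0$ and a real vector $h$, whose entries span $\Pc_n$, such that $g[f]+g[h]=Cg$.
\end{lemma}

\begin{proof}
\textbf{Step 1: absorbing small errors.} Since $|\nu|=1$, we have $g[\nu^{\otimes n}]=g[1]+n|d'\nu|^2$. Hence
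$$g[\nu]=n^{-1}g[\nu^{\otimes n}]+(1-n^{-1})g[1].$$
Let $f$ be real with entries in $\Pc_n$, so that $f=B\nu^{\otimes n}$ for a constant matrix $B$. For all small $\eta>0$,
\begin{equation}\label{eq:unit}
g[\nu]-\eta\,g[f]=g[h],\qquad h=\Big((n^{-1}-\eta B^TB)^{1/2}\nu^{\otimes n},\ (1-n^{-1})^{1/2}\Big).
\end{equation}
The entries of this $h$ span $\Pc_n$.

\noindent\textbf{Step 2: a decomposition.} Fix $\eps>0$ such that $\tilde g=g-2\eps g[\nu]$ is positive definite. We claim that there is a finite sum
\begin{equation}\label{eq:prim}
\tilde g=\sum_ic_i\,(k_i\cdot d'\vartheta)^2,\qquad k_i\in\ZZ^4,\quad c_i\in\Rc,\quad c_i>0 .
\end{equation}
By (R2) there are matrices $B_1,B_2$ over $\Rc$ such that, on the planes, $(\theta^u,\theta^y)=B_1d'\vartheta$ and $d'\vartheta=B_2(\theta^u,\theta^y)$. Thus $B_1B_2=I_2$. The form
$$G(\xi)=\tilde g(B_1\xi)+|\xi-B_2B_1\xi|^2,\qquad\xi\in\RR^4,$$
is positive definite, has coefficients in $\Rc$, and satisfies $G(d'\vartheta)=\tilde g$.

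The values of $G$ form a compact set of positive definite forms. They therefore lie in the interior of the convex cone generated by finitely many forms $(k_i\cdot\xi)^2$ with $k_i\in\ZZ^4$. A partition of unity gives $G=\sum c_i(k_i\cdot\xi)^2$ with $c_i>0$ continuous and $S_2$-invariant. Approximate the $c_i$ uniformly by elements of $\Rc$. The error has small coefficients in $\Rc$, and the $(k_i\cdot\xi)^2$ span all quadratic forms. So the error can be absorbed into the $c_i$, which proves \eqref{eq:prim}.

\noindent\textbf{Step 3: oscillations.} By (R3), $c_i=|h_i|^2$ for real vectors $h_i$ over $\Rc$. For an integer $l\ge1$,
$$g\big[l^{-1}h_ie^{ilk_i\cdot\vartheta}\big]=c_i(k_i\cdot d'\vartheta)^2+l^{-2}g[h_i].$$
Therefore
$$g=\eps g[\nu]+\sum_ig\big[l^{-1}h_ie^{ilk_i\cdot\vartheta}\big]+\Big(\eps g[\nu]-l^{-2}\sum_ig[h_i]\Big).$$
For large $l$, \eqref{eq:unit} shows that the last bracket has the form $g[\,\cdot\,]$. So $g=\eps g[\nu]+g[f_0]$ for a fixed real vector $f_0$ over $\Rc$. Let $n$ be so large that the entries of $f_0$ lie in $\Pc_n$. Applying \eqref{eq:unit} to $(\Re f,\Im f)$ now proves the lemma.
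\end{proof}

\subsection{Blocks and their kernels}

Define operators $L,Q$, which map $\Pc_n$ into $\Pc_{n+c}$, by
$$Lf=\rho^{7/2}\del_u(\rho^{3/2}f),\qquad Qf=\rho^{9/2}P(\rho^{3/2}f).$$
Write $\dot b=\delta_ub$, so that $L(bf)=bLf+\dot bf$. By (R2) there are finitely many $a_i\in\Rc$ and $b_i\in\Pc_1$ with
\begin{equation}\label{eq:one}
1=\sum_ia_i\dot b_i=\sum_ia_i\,(Lb_i-b_iL1).
\end{equation}

\begin{definition}
A \emph{block} is a pair $(f,V)$, consisting of a vector and a Hermitian matrix with entries in $\Rc+i\Rc$, such that $Qf=iVLf$. It has \emph{degree at most $n$} if the entries of $V$ lie in $\Pc_n+i\Pc_n$. Its \emph{kernel} is the function of two points
$$\kk(z,z')=Lf(z)^*\,V(z')\,Lf(z)\in\Rc\otimes\Rc .$$
We denote by $\Bc_n$ the set of kernels of blocks of degree at most $n$, and put $\Bc=\bigcup_n\Bc_n$.
\end{definition}

A block gives a solution $\phi=\rho^{3/2}f$ of $P\phi=i\rho^{-1}V\phi_u$. Its kernel records the sources that it produces for the scalar fields. Each $\Bc_n$ is a \emph{real vector space}. Indeed, direct sums of blocks add kernels, multiplying $f$ by a constant gives nonnegative multiples, and the block $(\bar f,-\bar V)$ has the opposite kernel.

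\begin{lemma}\label{lem:block}
Let $n$ be large, and let $f_1$ be a vector with entries in $\Pc_n+i\Pc_n$. There is a block $(f,V)$ with $f=(f_1,h)$, where $h$ is real, the entries of $h$ span $\Pc_n$, and $Lf$ is nowhere zero. If $f_1$ is real, this block has degree at most $n+c$ and its kernel is zero.
\end{lemma}

\begin{proof}
Take $h$ from Lemma \ref{lem:nash} and put $r=-iQf$. By \eqref{eq:cons}, $r^*Lf$ is real and $Lf\neq0$. By \eqref{eq:one} there is a real vector $\xi$, with entries in $\Pc_c$, such that $\xi^TLf=1$. The matrix
$$V=r\xi^T+\xi r^*-(r^*Lf)\,\xi\xi^T$$
is Hermitian and $VLf=r$. If $f$ is real, then $r$ is purely imaginary, so $r^*Lf=0$. In that case $V$ is antisymmetric and has degree at most $n+c$.
\end{proof}

On $\Rc\otimes\Rc$, let $L$ and the dot act in the first variable $z$. We regard $\Rc$ as the subalgebra of functions of $z$. Let $\Ic$ be the ideal of elements vanishing on the diagonal $z=z'$. It is generated by the differences $\Delta b=b(z)-b(z')$. Put
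$$\Theta^0=\kappa^{-1}\big(\cos\vartheta_0\,\Delta\sin\vartheta_0-\sin\vartheta_0\,\Delta\cos\vartheta_0\big),\qquad\Theta^\mu=\Delta X_\mu+w_\mu X_\mu\Theta^0 .$$
By (R2), the $z$-differential of $\Theta^\mu$ on the diagonal is $\theta^\mu$.

Modulo $\Ic^2$, the operation $\Delta$ obeys the Leibniz rule. So $\Ic/\Ic^2$ is generated over $\Rc$ by $\Theta^0$ and the $\Theta^\mu$. The relation $\sum X_\mu^{30/w_\mu}=1$ gives $\Theta^0\equiv\sum w_\mu^{-1}X_\mu^{30/w_\mu-1}\Theta^\mu$. Thus the three $\Theta^\mu$ already generate. Their differentials are independent, and hence
\begin{equation}\label{eq:I2}
\Ic^2=\{\kk\in\Rc\otimes\Rc:\ \kk\text{ and its first derivatives vanish on the diagonal}\}.
\end{equation}
Finally, let
$$e=\nu(z)\cdot\nu(z')-1=-\tfrac12|\nu(z)-\nu(z')|^2\in\Ic^2\cap(\Pc_1\otimes\Pc_1).$$

\begin{lemma}\label{lem:syz}
We have $\Ic^2\subset\Bc$. Moreover, $e^2\,(\Pc_{2n-c}\otimes\Pc_{n-2})\subset\Bc_n$ for a suitable $c$ and all large $n$.
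\end{lemma}

\begin{proof}
Let $n$ be large, and suppose that
\begin{equation}\label{eq:deg}
p\in\Pc_{n-c}\otimes\Pc_{n_1},\qquad q\in\Pc_{n-c}\otimes\Pc_{n_2},\qquad n_1+n_2\le n .
\end{equation}

\noindent\textbf{Step 1:} if $Lp,Lq\in\Ic$, then $Lp\,Lq\in\Bc_n$. By Lemma \ref{lem:block} there is a block $(f,V)$ of degree at most $n$, with zero kernel, such that $f$ is real and its entries span $\Pc_{n-c}$. Write $p=\zeta(z')^Tf(z)$ and $q=\eta(z')^Tf(z)$, where $\zeta,\eta$ have entries in $\Pc_{n_1},\Pc_{n_2}$. The hypothesis says that $\zeta^TLf=\eta^TLf=0$ when both factors are evaluated at the same point. So
$$\big(f,\ V+\tfrac12(\zeta\eta^T+\eta\zeta^T)\big)$$
is a block of degree at most $n$. Its kernel is $Lp\,Lq$.

\noindent\textbf{Step 2:} if $p,q\in\Ic^2$, then $pq\in\Bc_n$, for a larger $c$ in \eqref{eq:deg}. For $b,b'\in\Rc$, the rule $L(bp)=bLp+\dot bp$ gives
$$2\,\dot b\,\dot b'\,pq=L(bp)L(b'q)+L(b'p)L(bq)-L(bb'p)Lq-Lp\,L(bb'q).$$
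Every factor on the right lies in $\Ic$, so Step 1 applies to each product. Use this with $(b,b',p,q)$ replaced by $(b_i,b_l,a_ip,a_lq)$, and sum over $i,l$. By \eqref{eq:one} the left sides add up to $2pq$.

In particular $\Ic^4\subset\Bc$. Taking $p=f_1(z)f_3(z')\,e$ and $q=f_2(z)\,e$, with $f_1,f_2\in\Pc_{n-c-1}$ and $f_3\in\Pc_{n-2}$, proves the second assertion of the lemma.

\noindent\textbf{Step 3:} $\Ic^2\subset\Bc$. Write $\Theta=\Theta^u$, so that $\dot\Theta-1\in\Ic$. For $r\in\Ic^d$ with $d\ge1$, put
$$p=\sum_{l=0}^d\frac{(-1)^l}{(l+1)!}\,\Theta^{l+1}\,\delta_u^lr\in\Ic^{d+1}.$$
The derivative of this sum telescopes, and $Lp\equiv r$ modulo $\Ic^{d+1}$. Using this for $d=1$ and then $d=2$, we see that each $r\in\Ic$ is congruent to some $Lp\in\Ic$ modulo $\Ic^3$. A product of two elements of $\Ic$ is therefore congruent modulo $\Ic^4$ to a product $Lp\,Lq$ as in Step 1. Since $\Ic^4\subset\Bc$, the proof is complete.
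\end{proof}

It remains to match a kernel to first order on the diagonal. This amounts to a balance of energy and momentum between the spinor and the scalar fields.

\begin{lemma}\label{lem:jet}
For any finite family $v_k\in\Hc_{-1}$, the function $\rho(z)^7\rho(z')\sum_k(Pv_k)(z)\,v_k(z')$ lies in $\Bc$.
\end{lemma}

\begin{proof}
Given $\kk\in\Rc\otimes\Rc$, let $\sigma$ and $\sigma_\mu$ be the restrictions to the diagonal of $\rho(z)^{-7}\rho(z')^{-1}\kk$ and of its derivatives in $z'^\mu$. Then $\sigma\in\Hc_{-8}$ and $\sigma_\mu\in\Hc_{-8-w_\mu}$. We call $(\sigma,\sigma_\mu)$ the \emph{jet} of $\kk$. By \eqref{eq:I2} and Lemma \ref{lem:syz}, it suffices to find an element of $\Bc$ with the same jet as the given function. Let $\mathcal J$ be the vector space of jets of elements of $\Bc$.

\noindent\textbf{Step 1: available jets.} For a block, put $\phi=\rho^{3/2}f$. Since $\rho^{-1}V\phi_u=-iP\phi$, its jet is
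\begin{align*}
\sigma&=\Im(\phi_u^*P\phi),\\
\sigma_\mu&=\del_\mu\sigma-2\Im(\del_\mu\phi_u^*\,P\phi)\\
&=\del_\tau\Im(\phi_u^*\del_\mu\phi_u)+\del_u\Im(\phi_y^*\del_\mu\phi_y)-\del_y\Im(\phi_u^*\del_\mu\phi_y+\phi_y^*\del_\mu\phi_u).
\end{align*}
These expressions are additive over the components of $\phi$, and real components contribute nothing. By Lemma \ref{lem:block}, $\mathcal J$ contains their values on every scalar function $\phi=be^{i\varphi}$, where $b\in\Hc_{3/2}$, $\varphi=k\cdot\vartheta$ and $k\in\ZZ^4$.

These values are polynomials in $k$, so $\mathcal J$ contains all their coefficients. The part of degree three is
\begin{equation}\label{eq:C}
\sigma=C_{\tau uu}-C_{uyy},\qquad\sigma_\mu=\del_\tau C_{\mu uu}+\del_uC_{\mu yy}-2\del_yC_{\mu uy},
\end{equation}
with $C=b^2\,d\varphi\otimes d\varphi\otimes d\varphi$. Polarise in $b$ and in $k$, and use (R2). We find that $\mathcal J$ contains \eqref{eq:C} for \emph{every} symmetric tensor $C$ with $C_{\mu\mu'\mu''}\in\Hc_{3-w_\mu-w_{\mu'}-w_{\mu''}}$.

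\noindent\textbf{Step 2: matching.} We match $\sigma_\tau,\sigma_u,\sigma_y,\sigma$ in this order, without disturbing the quantities already matched. For the given function,
$$\sigma_\tau=\sum_kPv_k\,\del_\tau v_k=\tfrac12\del_\tau|\del_yv|^2+\tfrac12\del_u|\del_\tau v|^2-\del_y(\del_\tau v\cdot\del_yv).$$
This is matched by a choice of $C_{\tau uu},C_{\tau yy},C_{\tau uy}$. Next, $\sigma_u\in\Hc_{-13}$ is a divergence by (R4). It is matched by a choice of $C_{uuu},C_{uyy},C_{uuy}$.

The remaining error in $\sigma_y$ lies in $\Hc_{-11}$. Apply (R4) in weight $-11$ and then in the weights $-10,-8$. The error becomes a sum of terms $b_u$, $b_{\tau\tau}$, $b_{\tau y}$, $b_{yy}$, where each $b$ has the appropriate weight and subscripts denote derivatives. These terms are produced as follows, with $\sigma_\tau=\sigma_u=0$:
$$
\begin{array}{l|l}
\text{nonzero components of }C&\sigma_y\\\hline
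C_{yyy}=b&b_u\\
C_{uuy}=b_\tau,\quad C_{uuu}=2b_y&b_{\tau\tau}\\
C_{uuu}=b_u/2,\quad C_{uyy}=-b_\tau/2&b_{\tau y}\\
C_{uuy}=-b_u/4,\quad C_{uyy}=-b_y/2,\quad C_{yyy}=b_\tau/4&b_{yy}
\end{array}
$$
Finally, the error in $\sigma$ lies in $\Hc_{-8}$. By (R4) in the weights $-8,-7$, it is a sum of terms $b_u$, $b_y$, $b_{\tau\tau}$. These are produced as follows, with all $\sigma_\mu=0$:
$$
\begin{array}{l|l}
\text{nonzero components of }C&\sigma\\\hline
C_{\tau uu}=b_u,\quad C_{\tau yy}=-b_\tau&b_u\\
C_{\tau uu}=b_y,\quad C_{\tau uy}=b_\tau/2&b_y\\
C_{uyy}=-b_{\tau\tau},\quad C_{uuy}=-2b_{\tau y},\quad C_{uuu}=b_{\tau u}-4b_{yy}&b_{\tau\tau}
\end{array}
$$
In each row the components have the weights required in Step 1.
\end{proof}

\subsection{Closing the system}

\begin{proof}[Proof of Proposition \ref{prop:ss}]
The entries of $\nu^{\otimes n}$ span $\Pc_n$. So there is a basis $p_1,\dots,p_K$ of $\Pc_n$ with
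$$(1+e)^n=\nu^{\otimes n}(z)\cdot\nu^{\otimes n}(z')=\sum_kp_k(z)p_k(z').$$
Put $v_k=\rho^{-1}p_k$ and
$$\kk_n=\rho(z)^7\sum_k(Pv_k)(z)\,p_k(z')=\rho(z)^7P_z\big(\rho(z)^{-1}(1+e)^n\big).$$
Lemma \ref{lem:jet} gives $\kk_n\in\Bc$. We claim that $\kk_n\in\Bc_n$ for large $n$. This means that no scalar fields other than the $v_k$ are needed.

By the product rule,
$$\kk_n=(1+e)^nr_0+n(1+e)^{n-1}r_1+n(n-1)(1+e)^{n-2}r_2,$$
where $r_l\in\Pc_c\otimes\Pc_l$ does not depend on $n$. Expand the powers of $1+e$ to first order in $e$. This gives $\kk_n=\kk_n'+\kk_n''$, with
$$\kk_n'\in\Pc_c\otimes\Pc_3,\qquad\kk_n''\in e^2\,(\Pc_{n+c}\otimes\Pc_{n-2}).$$
By Lemma \ref{lem:syz}, $\kk_n''\in\Bc_n$ for large $n$. Hence $\kk_n'$ lies in $\Bc\cap(\Pc_c\otimes\Pc_3)$. This is a finite-dimensional space independent of $n$, so it is contained in $\Bc_n$ for large $n$. The claim follows.

Fix such an $n$, and let $(f,V)$ be a block of degree at most $n$ with kernel $c_0^{-1}\kk_n$. After taking the direct sum with a real block from Lemma \ref{lem:block}, we may assume that $Lf$ is nowhere zero. Write $V=\sum_kp_kT_k$ with constant Hermitian matrices $T_k$, and put $\phi=\rho^{3/2}f$. The relation $Qf=iVLf$ is the first equation of \eqref{eq:model}. The identity of the kernels reads
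$$\sum_k(\phi_u^*T_k\phi_u)(z)\,p_k(z')=c_0^{-1}\sum_k(Pv_k)(z)\,p_k(z').$$
Since the $p_k$ are linearly independent, this is the second equation. The scaling properties hold because the elements of $\Rc$ are invariant under $S_2$.
\end{proof}

%=====================================================================
\section{Proof of Theorem \ref{thm:blowup}}\label{sec:blowup}

Apply Proposition \ref{prop:ss} with $c_0=H_{11}/A_{11}$, and divide the resulting matrices by $A_{11}$. These are the matrices $T_k$ of the theorem, and they do not depend on $M$ or $m$. Then
$$U_*=(\phi_u,-\phi_y,v)$$
is a smooth solution of $(E_0)$ on $\RR^3\setminus\{0\}$, and $\Sc_{1/2}U_*=U_*$. We construct a solution of $(E_1)$ that is asymptotic to $U_*$ at the origin.

\subsection{The renormalisation map}

Let
$$\Kc=\{t\le-|x|\},\qquad\Sigma=\Kc\cap\{t=-1\},\qquad\Kc_1=\Kc\cap\{-1\le t\le-1/64\}.$$
The set $S_{1/2}\Sigma$ is a flat spacelike disc on which $-1/2\le t\le-1/32$, so it lies in $\Kc_1$. Let
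$$\Xc^n=H^n(\Sigma)\times H^{n+1}(\Sigma)\times H^n(\Sigma),\qquad n\ge2,$$
be the real space of data $(\psi,v,\del_tv)$ on $\Sigma$. Denote its norm by $\|\cdot\|_n$, and the data of $U_*$ by $\xi_*$.

For small $\xi\in\Xc^n$ and small $\lambda$, solve $(E_\lambda)$ in $\Kc_1$ with data $\xi_*+\xi$, and apply $\Sc_{1/2}$. The result solves $(E_{\lambda/2})$. We write its data on $\Sigma$ as $\xi_*+\mathcal T(\xi,\lambda)$. Thus $\mathcal T(0,0)=0$.

The map $\mathcal T$ is well defined and smooth near $(0,0)$, with values in $\Xc^n$. To see this, consider the linear Cauchy problems for $D$ and $P$ with data in $\Xc^n$ and sources in $H^n(\Kc_1)$. Energy estimates bound their solutions in $H^n(\Kc_1)\times H^{n+1}(\Kc_1)$. They also bound the induced data on $S_{1/2}\Sigma$, with no loss of derivatives. Since $H^n(\Kc_1)$ is an algebra, $(E_\lambda)$ becomes a fixed point equation that is polynomial in the unknown and in $\lambda$. Its linearisation at $U_*$ is a linear Cauchy problem with smooth coefficients, and is therefore invertible. The implicit function theorem applies.

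Let $\Lc=\del_\xi\mathcal T(0,0)$. It is obtained by solving the linearised system and applying $\Sc_{1/2}$. It is bounded on each $\Xc^n$.

\begin{lemma}\label{lem:spec}
For all sufficiently large $n$, the spectrum of $\Lc$ on the complexification of $\Xc^n$ consists, in $\{|\zeta|\ge1/2\}$, of finitely many eigenvalues of finite multiplicity. Their generalised eigenvectors are smooth on the closed disc $\Sigma$.
\end{lemma}

\begin{proof}
Let $(\chi,\eta)$ solve the linearised system with data $\xi$. Put $W=(\chi,\eta,\del\eta)$ and
$$[\xi]_n^2=\sum_{|I|=n}\|\del^IW\|_{L^2(\Sigma)}^2,$$
where $\del^I$ is a derivative in $(\tau,u,y)$. The equations express these derivatives in terms of the data. So $[\xi]_n+\|\xi\|_{n-1}$ is equivalent to $\|\xi\|_n$.

For $|I|=n$, the pair $\del^I(\chi,\eta)$ solves the same linearised system, with a source containing at most $n-1$ derivatives of $W$. The basic energy estimate gives
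$$\|\del^IW\|_{L^2(S_{1/2}\Sigma)}\le C\|\del^IW\|_{L^2(\Sigma)}+C_n\|\xi\|_{n-1},$$
with $C$ independent of $n$. Since $U_*$ is invariant, $\Sc_{1/2}(\chi,\eta)$ again solves the linearised system. Under this rescaling each derivative gains a factor $2^{-w_\mu}\le1/2$. Hence
\begin{equation}\label{eq:LY}
[\Lc\xi]_n\le C_02^{-n}[\xi]_n+C_n\|\xi\|_{n-1},
\end{equation}
with $C_0$ independent of $n$.

We now use a standard consequence of such inequalities; compare \cite{Hennion}. Let $C_02^{-n}<1/4$. For $|\zeta|>1/4$, \eqref{eq:LY} gives
$$\|\xi\|_n\lesssim\|(\zeta-\Lc)\xi\|_n+\|\xi\|_{n-1}.$$
The embedding $\Xc^n\subset\Xc^{n-1}$ is compact, so $\zeta-\Lc$ has finite-dimensional kernel and closed range. It is invertible for large $|\zeta|$. By stability of the index and the analytic Fredholm theorem, the spectrum in $\{|\zeta|>1/4\}$ is discrete and has finite multiplicity.

Let $n'>n$. The resolvents on $\Xc^n$ and $\Xc^{n'}$ agree on $\Xc^{n'}$ wherever both exist. So the spectral projection $\Pi_\zeta$ of an eigenvalue with $|\zeta|\geq 1/2$ maps $\Xc^{n'}$ into itself. Since $\Pi_\zeta$ has finite rank and $\Xc^{n'}$ is dense in $\Xc^n$, its range is $\Pi_\zeta\Xc^{n'}\subset\Xc^{n'}$. This holds for every $n'$.
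\end{proof}

\subsection{Construction of the singular solution}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
\textbf{An orbit converging to $U_*$.} Fix $n$ as in Lemma \ref{lem:spec}, and choose $\theta\in(1/2,1)$ such that $\Lc$ has no spectrum on $|\zeta|=\theta$. Let $\Pi$ be the spectral projection for $\{|\zeta|>\theta\}$. It is real, and its range is a finite-dimensional space of smooth data on which $\Lc$ is invertible. For some $\theta_-<\theta<\theta_+$ and all $l\ge0$,
$$\|\Lc^l(1-\Pi)\|\lesssim\theta_-^l,\qquad\|\Lc^{-l}\Pi\|\lesssim\theta_+^{-l}.$$
Let $\lambda_0$ be a small power of $1/2$, and put $\lambda_l=2^{-l}\lambda_0$. Consider the equations
\begin{equation}\label{eq:LP}
\xi_l=\sum_{0\le i<l}\Lc^{l-1-i}(1-\Pi)\mathcal N_i-\sum_{i\ge l}\Lc^{l-1-i}\Pi\,\mathcal N_i,\qquad\mathcal N_i=\mathcal T(\xi_i,\lambda_i)-\Lc\xi_i .
\end{equation}
We have $\|\mathcal N_i\|_n\lesssim\|\xi_i\|_n^2+\lambda_i$, and the Lipschitz constant of $\mathcal N_i$ in $\xi_i$ is $O(\|\xi_i\|_n+\lambda_i)$. Recall that $\theta>1/2$. For a suitable $C$ and small $\lambda_0$, the right side of \eqref{eq:LP} is therefore a contraction of the ball
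$$\sup_{l\ge0}\theta^{-l}\|\xi_l\|_n\le C\lambda_0 .$$
The fixed point satisfies $\xi_{l+1}=\mathcal T(\xi_l,\lambda_l)$. Moreover $\xi_0$ lies in the range of $\Pi$, so it is smooth. \vspace{5pt}

\noindent\textbf{The solution in the cone.} Let $U_l$ be the solution of $(E_{\lambda_l})$ in $\Kc_1$ with data $\xi_*+\xi_l$. By persistence of regularity and induction, every $U_l$ is smooth. The function $\Sc_{\lambda_l}^{-1}U_l$ solves the original system $(E_1)$ in $S_{\lambda_l}\Kc_1$. Two consecutive functions have the same data on $S_{\lambda_{l+1}}\Sigma$. By uniqueness they fit together to a smooth solution $(\psi,v)$ in the part of $\Kc\setminus\{0\}$ to the future of $S_{\lambda_0}\Sigma$.

Sobolev embedding gives $\|U_l-U_*\|_{L^\infty(\Kc_1)}\lesssim\lambda_0\theta^l$. Since $\phi_u$ is nowhere zero, for small $\lambda_0$ we obtain
\begin{equation}\label{eq:rate}
\rho^{-7/2}\lesssim|\psi_+|\lesssim\rho^{-7/2},\qquad|\psi_-|\lesssim\rho^{-3/2},\qquad|v|\lesssim\rho^{-1}.
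\end{equation}
In particular $|\psi|$ is comparable to $|t|^{-7/2}$ along the light ray $u=y=0$. \vspace{5pt}

\noindent\textbf{Initial data.} For small $t_0>0$, the solution is smooth on the closed disc $\Kc\cap\{t=-t_0\}$, which we parametrise by $(u,y)$. We have $\rho\ge\max(|u|^{1/5},|y|^{1/3})$. The power $-7$ of this maximum is locally integrable in $(u,y)$, because $7<5+3$. By \eqref{eq:rate}, the $L^2$ norms of $\psi$ and $v$ on the disc tend to zero as $t_0\to0$.

Choose $t_0<1/2$ so that the sum of these norms is less than $\eps/2$. Extend $(\psi,v,\del_tv)$ smoothly from the disc, and cut off in a thin annulus around it. This gives $C^\infty$ data supported in the unit disc, with $\|\psi_0\|_{L^2}+\|v^0\|_{L^2}\le\eps$.

Prescribe these data at $t=-t_0$. If the solution existed up to and including $t=0$, it would be bounded there. By finite speed of propagation it would coincide with $(\psi,v)$ in $\Kc\cap\{-t_0\le t<0\}$, contradicting \eqref{eq:rate}. Its lifespan is therefore at most $t_0$. A translation in time completes the proof.
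\end{proof}

%=====================================================================
\end{document}
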